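\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IB}{\mathbb{B}}
\newcommand{\h}[1]{\langle #1\rangle}
\newcommand{\ga}{\mathsf{a}}
\newcommand{\gb}{\mathsf{b}}
\newcommand{\gc}{\mathsf{c}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\se}{\mathsf{e}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Quenched crossing velocities]{Crossing velocities for a quenched random walk in a random potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
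A simple random walk on $\IZ^d$, $d\ge2$, is killed by an i.i.d.\ non-negative potential and conditioned, in a fixed environment, to reach a distant point. For bounded potentials with a smooth law, such as the uniform law on $[0,1]$, we prove that the walk has a deterministic asymptotic speed in every direction. The disorder may be arbitrarily strong, and the potential need not be bounded away from zero. We deduce the quenched law of large numbers for the walk with any supercritical drift.
\end{abstract}
\maketitle

\section{Introduction}

\subsection*{Model description and main results}
Let $d\ge2$ and let $\xi(z)$, $z\in\IZ^d$, be independent standard Gaussian variables under $\IP$. We study the potential $V(z)=\phi(\xi(z))$, where
\begin{equation}\label{V}
\phi:\IR\to(0,\infty)\text{ is strictly increasing and }C^2,\quad \phi\text{ and }\phi''\text{ are bounded.}
\end{equation}

\begin{remark}{\em
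Every law with a positive $C^1$ density on a compact subinterval of $[0,\infty)$ has this form. The class is closed under $V\mapsto\lambda+\gamma V$ for $\lambda\ge0$ and $\gamma>0$, and it allows $\operatorname{essinf}V=0$.}
\end{remark}

Let $(S_n)$ be a simple random walk started at $x$ under $P^x$, and let $\tau_y$ be the hitting time of $y$. The cost of a crossing and the quenched path measure are defined by
\begin{align*}
e^{-a(x,y)}&=E^x\Big(e^{-\sum_{n<\tau_y}V(S_n)};\,\tau_y<\infty\Big),\\
Q_{x,y}(A)&=e^{a(x,y)}E^x\Big(e^{-\sum_{n<\tau_y}V(S_n)};\,A,\ \tau_y<\infty\Big).
\end{align*}
Thus $Q_{x,y}$ is the law of the walk killed with probability $1-e^{-V(z)}$ at each visit to $z$, given that it reaches $y$. By the shape theorem \cite{Ze98}, there is a norm $\alpha_V$ such that $a(0,y)=\alpha_V(y)+o(\|y\|)$ almost surely. The decay rate of $\IE e^{-a(0,y)}$ is a norm $\beta_V\le\alpha_V$.

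\begin{theorem}\label{main}
Assume \eqref{V}. For every $v\ne0$ the function $\lambda\mapsto\alpha_{\lambda+V}(v)$ is continuously differentiable on $[0,\infty)$. Let $t(v)\in(0,\infty)$ be its derivative at $0$. Almost surely, for every unit vector $v$,
\[
E_{Q_{0,y}}\Big|\frac{\tau_y}{\|y\|}-t(v)\Big|\to0\qquad\text{as }\|y\|\to\infty,\ \frac{y}{\|y\|}\to v .
\]
\end{theorem}

For $h\in\IR^d$, let $Q^h_n$ be the probability measure whose density with respect to $P^0$ is proportional to $\exp(h\cdot S_n-\sum_{k<n}V(S_k))$. Adding a constant to $V$ does not change it.

\begin{theorem}\label{drift}
Assume \eqref{V}. The unit ball of $\alpha_V$ is strictly convex. Suppose that $\inf\phi=0$ and that $h$ is supercritical, that is, $h\cdot y>\alpha_V(y)$ for some $y$. Then there is a deterministic $u(h)\ne0$ such that, almost surely, $Q^h_n(\|S_n/n-u(h)\|>\epsilon)$ decays exponentially for every $\epsilon>0$.
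\end{theorem}

\subsection*{Motivation and open problems}
Sznitman \cite{Sz95} proved that the quenched crossing time of Brownian motion in a Poissonian potential grows linearly. Kosygina and Mountford \cite{KM12} proved the annealed counterpart on $\IZ^d$ and showed that the annealed speed exists when $d=1$. Ioffe and Velenik \cite{IV08,IV12} established the annealed law of large numbers for $d\ge2$.

The existence of the annealed speed comes from a renewal structure. It carries over to the quenched model when $\alpha=\beta$, as happens for weak disorder with a positive mass in $d\ge4$ \cite{Fl08,Zy09}. It does not carry over in strong disorder, which covers $d=2,3$ with any positive mass \cite{Zy13}. The quenched law of large numbers is posed as an open question in \cite[Section 1.2]{IV10}.

By concavity, $\alpha_{\lambda+V}(v)$ is differentiable outside a countable set of $\lambda$, but this says nothing about a given potential. At an exceptional value, paths with two different speeds would have the same cost. Such a first-order transition does occur in first-passage percolation with atomic weights \cite{KRS23}, and our task is to rule it out. Regularity in the direction, as opposed to $\lambda$, has recently been obtained for planar zero-temperature models: see \cite{OA26} for exponential and Gamma first-passage percolation and \cite{JRS26} for last-passage percolation. We do not use these results.

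The proof needs the smoothness in \eqref{V}, so Bernoulli potentials are not covered. We also leave open the case of a critical drift.

\subsection*{Organization of the paper}
In strong disorder the proof has three parts. First, every length $r$ has an energy scale $\sigma(r)$. Typical connections at that length cost $O(\sigma(r))$ more than their linear cost, while any multiple of $\sigma(r)$ can be saved with probability bounded below. Second, by planting such savings at many scales, we show that the crossing time of a block forgets small changes of its endpoints. Third, we plant whole blocks on a long path. Paths of both competing speeds then contain the same blocks with positive frequency, which is impossible.

Section~\ref{s2} proves the theorems modulo the first two parts. Section~\ref{s3} proves the loss of memory. Sections~\ref{s4}--\ref{s6} construct $\sigma$ and do not depend on Section~\ref{s3}. The key estimate, in Section~\ref{s5}, prevents $\sigma$ from growing slowly. Three general lemmas are in the Appendix.

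Several ideas come from earlier work. Proposition~\ref{alex} is a form of Alexander's convex hull argument \cite{Al97} without logarithmic losses. Lemma~\ref{gauss} adapts the deviation inequalities of \cite{PV18,Ch23} for convex functions of Gaussian vectors. Independent parallel trials and nested grids also appear in \cite{OA26}. Forcing geodesics through planted regions is in the spirit of \cite{BK93,GM21}.

\section{Proofs of the main theorems}\label{s2}

\subsection*{Notation}
Write $|y|=\alpha_V(y)$ and $\IB(r)=\{y:|y|\le r\}$. Fix $v$ with $|v|=1$ and a linear form $\h{\cdot}\le|\cdot|$ with $\h v=1$. We call $\h p$ the \emph{height} of $p$ and put $\psi(y)=|y|-\h y\ge0$. A lattice point nearest to $y$ is denoted $[y]$, and $\bar D$ is the set of sites of $D$ together with their neighbors. The norm with unit ball $B$ is $\|\cdot\|_B$. Constants $c,C$ may change from line to line.

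The \emph{weight} of a path $\gamma=(\gamma_0,\dots,\gamma_n)$ is
\[
(2d)^{-n}\exp\Big(\h{\gamma_n-\gamma_0}-\sum_{i<n}V(\gamma_i)\Big).
\]
Its \emph{plain weight} omits the height term. Let $e^{-X_S(p,q)}$ be the total weight of the paths from $p$ that stop at their first visit to $q$ and stay in $S$ until then. Put $X=X_{\IZ^d}$, so that $X(p,q)=a(p,q)-\h{q-p}$. These costs increase with $V$, obey the triangle inequality, and satisfy $-\h{q-p}\le X(p,q)\le C|q-p|$. Subadditivity gives $\IE X(0,y)\ge\psi(y)$. The \emph{gain} of a set is
\[
G(S)=\max_{p,q\in S}\,(-X_S(p,q)).
\]
By the strong Markov property, with $z_0=p$ and $z_{n+1}=q$,
\begin{equation}\label{visit}
Q_{p,q}(\text{visit }z_1,\dots,z_n\text{ in order})\le\exp\Big(X(p,q)-\sum_{i=0}^nX(z_i,z_{i+1})\Big).
\end{equation}
If paths are not stopped at their first visit to $q$, their weight is multiplied by the total weight $\mathcal G_S(q)$ of the loops at $q$ in $S$. A walk reaches a given site at distance $\varrho$ before returning with probability at least $c/\log(2+\varrho)$ when $d=2$, and it is transient when $d\ge3$. Hence
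\begin{equation}\label{loops}
\mathcal G_S(q)\le C\log(2+\varrho),
\end{equation}
where $\varrho$ is the distance from $q$ to the nearest site that lies outside $S$ or has $\xi\ge0$. This factor appears whenever we cut a path at a time that is not a first visit. We absorb it into the logarithmic errors.

\subsection*{Reduction to differentiability}
Let $f$ be a $C^2$ function with $f(0)=0$, and put $N(\gamma)=\sum_{i<n}f(V(\gamma_i))$. An index $\delta$ refers to the potential $V+\delta f(V)$, which satisfies \eqref{V} for small $|\delta|$. Since $|f(V)|\le CV$, Jensen's inequality gives
\begin{equation}\label{cont}
a^{\delta'}\le(1+C|\delta-\delta'|)\,a^{\delta},
\end{equation}
and likewise for restricted costs, for $\alpha_\delta$ and for $\beta_\delta$.

\begin{theorem}\label{diff}
The concave function $\delta\mapsto\alpha_\delta(v)$ is differentiable at $0$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
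Take $0\le f\le1$ with $f=1$ on $[\epsilon,\infty)$. We have $-\log E_{Q_{0,y}}e^{-\delta N}=a^\delta(0,y)-a(0,y)$. By Theorem~\ref{diff} and the shape theorem for rational $\delta$, the ratio $N/\|y\|$ concentrates exponentially at a constant $t_\epsilon(v)$.

Given that the walk visits $z$, its mean number of visits is at most $\mathcal G(z)$. By Lemma~\ref{peierls} and \eqref{loops}, almost surely every connected set of $n$ sites containing $0$, with $n$ large, has $\sum V\ge cn$ and $\sum\mathcal G^2\le Cn$. (For the second bound, apply the lemma to the events $\{\varrho\ge2^i\}$ with $2^i\le C\log n$.) Such a set also has at most $C\,\IP(V<\epsilon)^{1/d}n+o(n)$ sites with $V<\epsilon$. The first bound shows that the range of the walk has mean size $O(\|y\|)$. The other two then show that $\limsup E_{Q_{0,y}}(\tau_y-N)/\|y\|$ tends to $0$ with $\epsilon$. So $\tau_y/\|y\|$ converges in mean to $t(v)=\lim t_\epsilon(v)$.

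The right derivative of $\alpha_{\lambda+V}(v)$ at $0$ is at most $t(v)$ by Jensen's inequality. It is at least $t_\epsilon(v)$ because $\lambda\ge\lambda f$, so it equals $t(v)$. For $\lambda>0$, apply Theorem~\ref{diff} to $\lambda+V$ with $f=1$ on $[\lambda,\infty)$. A differentiable concave function is $C^1$.
\end{proof}

We use two annealed facts, from \cite[Section 3]{IV08} if $\inf\phi>0$ and from \cite[Theorems B and 2, Section 3.1]{IV12} if $\inf\phi=0$. First, the unit ball of $\beta_V$ is strictly convex. Second, let $\h\cdot$ support $\beta_V$. Outside a set of mean weight $O(e^{-c|y|})$, every path from $0$ to $y$ consists of an initial piece, irreducible pieces of positive height, and a final piece, and its mean weight factorizes over them. The mean weights of the irreducible pieces sum to $1$, and all three kinds have exponential tails in their displacement.

\begin{proof}[Proof of Theorem~\ref{diff} when $\beta_V(v)=1$]
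We may choose $\h\cdot\le\beta_V$. By H\"older's inequality, comparing with the potential $V/2$, the exponential bounds above persist when $V$ becomes $V+\delta f(V)$ and $\h\cdot$ becomes $(1+t)\h\cdot$, for small complex $\delta,t$. The total irreducible weight is therefore analytic in $(\delta,t)$, with positive $t$-derivative. It equals $1$ along an analytic curve $t(\delta)$ with $t(0)=0$, and on this curve the mean weight from $0$ to $y$ is bounded. Thus $\alpha_\delta(v)\ge\beta_\delta(v)\ge1+t(\delta)$, with equality at $0$. A concave function touched from below by a smooth one is differentiable there.
\end{proof}

\subsection*{The energy scale}
From now on we assume
\begin{equation}\label{strong}
\beta_V(v)<1 .
\end{equation}
Define the convex bodies
\[
K(r,s)=\{y\in\IR^d:|y|\le r,\ \psi(y)\le s\},\qquad B(r,s)=K(r,s)-K(r,s).
\]
They are homogeneous in $(r,s)$, and $\IB(r\wedge s)\subset B(r,s)\subset\IB(2r)$. The next theorem is proved in Section~\ref{s6}.

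\begin{theorem}\label{scales}
There are a nondecreasing function $\sigma\ge1$ and $\epsilon_0>0$ such that the following hold, with $B_r=B(r,\sigma(r))$ and $r$ large.
\begin{itemize}
\item[(a)] $c\rho^c\sigma(r)\le\sigma(\rho r)\le C\rho^{1-c}\sigma(r)$ for $\rho\ge1$, and $\IE X(0,y)^+\le C(\psi(y)+\sigma(|y|))$.
\item[(b)] If $\psi(y)\le s$, then $y+\epsilon_0B(|y|,s)\subset K(2|y|,Cs)$.
\item[(c)] $\IP(G(B_r)\ge A_0\sigma(r))\ge c(A_0)>0$ for every $A_0$. Also, for $\mu\ge1$, $\IP(\min_{p,q\in B_r}X(p,q)\le-\mu\sigma(r))\le Ce^{-\mu^c}$.
\item[(d)] For all $\mu,\epsilon$ there is $\kappa$ such that, with probability at least $1-\epsilon$, every pair $p,q\in\mu B_r$ with $|q-p|\ge r/\mu$ has this property: if one of $X(p,q)$ and $\psi(q-p)$ is at most $\mu\sigma(r)$, then the other is at most $\kappa\sigma(r)$.
\end{itemize}
The theorem applies to $V+\delta f(V)$ with constants uniform for small $|\delta|$.
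\end{theorem}

\begin{proof}[Proof of Theorem~\ref{drift}]
If the unit sphere contained a segment, its midpoint would satisfy \eqref{strong}, by strict convexity of $\beta_V$. Let $y$ be an extreme point of the corresponding face and $y'$ another point of it. Letting $s\to0$ in (b) gives $\psi(y+\epsilon_0(y-y'))=0$, which contradicts extremality.

Under $Q^h_n$, the ratio $S_n/n$ satisfies a large deviation principle \cite{Ze98}. For supercritical $h$, there is $\lambda>0$ such that $h$ supports $\alpha_{\lambda+V}$. The zeros of the rate function are the $u$ such that $\alpha_{\lambda+V}(u)=h\cdot u$ and $1$ lies between the one-sided $\lambda$-derivatives of $\alpha_{\lambda+V}(u)$ \cite[Section 2.1]{IV10}. Strict convexity determines the direction of $u$, and Theorem~\ref{main} determines its length.
\end{proof}

\subsection*{Gates}
Let $L$ be large, and let $x\in\IZ^d$ satisfy $L/2\le|x|\le2L$ and $\psi(x)\le\sigma(L)$. Put $Q=Q_{0,x}$ and $F=X(0,x)$. The \emph{position} of $p$ is $\pi(p)=a(0,p)$.

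We work on the \emph{shape event}: for all $p\in\IB(CL)$ and $\varrho\ge C\log L$, the killed walk from $p$ leaves $p+\IB(\varrho)$ with probability at most $e^{-\varrho/2}$, and this ball contains a site with $\xi\ge0$. By Lemma~\ref{cg} it fails with probability at most $L^{-10d}$, which is negligible in all our counts. On this event, a cost between points at distance $O(r)$, with $r\gg\log L$, changes by $o(1)$ if paths are confined to a ball of radius $Cr$. Since $|N|\le C\sum V$, we also have, for $n\ge0$,
\begin{equation}\label{order}
Q(\text{visit $p$, then $q$, with $|N|\ge n$ in between})\le L^Ce^{\pi(q)-\pi(p)-cn}.
\end{equation}
The same holds for $Q_{p_0,q_0}$ with $a(p_0,\cdot)$ or $-a(\cdot,q_0)$ in place of $\pi$. In particular, position increases along the path up to an error $C\log L$.

Consider a scale $r$ with $s=\sigma(r)\ge\epsilon_1\log L$, where $\epsilon_1>0$ is a constant. Note that $r/s\to\infty$. Let $\Lambda=10/\epsilon_0$. A \emph{net} for a symmetric convex body is a maximal subset of $\IZ^d$ whose nonzero differences avoid the body. A \emph{gate} of scale $r$ is a point $\gc\in\IB(CL)$ of a fixed net for $B_r$, at distance at least $Cr$ from $0$ and $x$. Its \emph{doors} are
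\[
D^\pm=\gc\pm[\Lambda rv]+B_{r'}.
\]
Here $r'=r$, except in the last proof of this section, where $r'/r$ is a small constant.

A path \emph{passes} $\gc$ if it visits $D^+$ after $D^-$. It then contains a \emph{crossing}: a path from $\bar D^-\setminus D^-$ to $D^+$ that avoids both doors until its last point. Let $X^{\gc}$ be the cost of the paths that do not pass $\gc$, and define the \emph{gap} $\Gamma(\gc)=X^\gc(0,x)-F$.

With $S=\gc+\IB(Cr)$ and $A=A_0s$, a gate is called
\begin{itemize}
\item \emph{sound} if $X_S(q,\gc)\le\kappa s$ and $X_S(\gc,q')\le\kappa s$ for all $q\in\bar D^-$ and $q'\in\bar D^+$, the crossings in $S$ have total weight at most $e^{\kappa s}$, and those of them that leave $\gc+\mu B_r$ have weight at most $e^{-3\kappa s}$;
\item \emph{open} if $X(0,q)+X(q',x)\le F+\kappa's$ for all $q,q'\in\bar D^-\cup\bar D^+$;
\item \emph{binding} if it is sound and $\Gamma(\gc)\ge A/4$;
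\item \emph{strongly binding} if it is sound and $\Gamma(\gc)\ge A/2$.
\end{itemize}
The constants are chosen in the order $\kappa$, $\mu$, $\epsilon_1$, $\kappa'$, $A_0$, with $\kappa'$ and $A_0$ large in terms of the earlier ones. The next lemma is proved in Section~\ref{s6}.

\begin{lemma}\label{rich}
For suitable $\kappa,\mu$, a gate is sound with probability at least $0.9$.

Let $\mathcal E$ be an event of probability at least $0.1$ that depends on $V$ in $\IB(Cr)$. Let $(L/r)^{1/8}\le\ell/r\le L/(4r)$. Call an interval of length $\ell$ \emph{rich} if it contains the positions of at least $c\ell/r$ open gates in $(L/r)^3B_r$ at which the translate of $\mathcal E$ occurs. For suitable $\kappa'$ and $c$, the set of $t\in[0,|x|-\ell]$ such that $[t,t+\ell]$ is not rich has expected measure at most $CL(r/\ell)^c$.
\end{lemma}

To \emph{plant} at $\gc$, we replace the environment $\omega$ by an environment $\omega^\gc$ with law $\IP(\,\cdot\mid G(D^-)\ge A,\ G(D^+)\ge A)$. By Harris's inequality, we can couple them so that $\omega^\gc\le\omega$, with equality off the doors. Suppose that $\mathcal O,\mathcal O'$ are random sets of gates such that $\gc\in\mathcal O(\omega)$ implies $\gc\in\mathcal O'(\omega^\gc)$. Then Theorem~\ref{scales}(c) gives
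\begin{equation}\label{plant}
\IE\,\#\mathcal O\le C\,\IE\,\#\mathcal O' .
\end{equation}
Primes will denote quantities in $\omega^\gc$. Planting changes positions by at most $Cr$. Let $G^*$ be the maximum of $-X'(q,q')$ over $q,q'\in\bar D^-\cup\bar D^+$.

\begin{lemma}\label{gates}
\begin{itemize}
\item[(a)] If $\gc$ is sound, the paths from $p$ to $q$ that pass $\gc$ have weight at most $e^{4\kappa s-X(p,\gc)-X(\gc,q)}$. If they are also required not to pass a gate $\gb$ whose doors avoid $S$, then $X$ may be replaced by $X^\gb$.
\item[(b)] An interval of length $r$ contains the positions of at most $C$ strongly binding gates of scale $r$.
\item[(c)] If $\gc$ is sound and open in $\omega$, then it is strongly binding in $\omega^\gc$, and $|F-F'-G^*|\le2\kappa's$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Replace a crossing by the two connections through $\gc$ in $S$.

(b) Let $\gc$ be strongly binding. With $Q$-probability $1-o(1)$, the path contains a crossing that lies in $\gc+\mu B_r$ and whose endpoints satisfy $X(0,q)+X(q',x)\le F+2\kappa s$. Soundness then gives $X(0,q)-3\kappa s\le X(0,\gc)\le X(0,q')+3\kappa s$. Hence $\pi(q)\le\pi(\gc)-3r$ and $\pi(q')\ge\pi(\gc)+3r$. Fix $t$ within $r$ of $\pi(\gc)$. By \eqref{order}, the first point of the path with position at least $t$ lies in $\gc+\mu B_r$ with probability at least $3/4$. So any two of the gates in question differ by an element of $2\mu B_r$.

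(c) Planting preserves soundness. Openness and the triangle inequality give $|X(0,q)+X(q',x)-F|\le\kappa's$. Cutting paths at their first and last visits to the doors proves the estimate on $F'$.

Let $G^\pm\ge A$ be the largest gain in $\omega^\gc$ between two points of $\bar D^\pm$, using paths that avoid the other door. Going through $\gc$ gives
\[
F'\le F+2\kappa's-G^--G^+ .
\]
A path that does not pass $\gc$ either visits at most one door, or makes all its visits to $D^+$ before those to $D^-$. In the second case it loses height at least $r$ in between. So the cost of these paths is at least $F-2\kappa's-\max(G^+,G^-,G^++G^--r)$. Therefore $\Gamma'(\gc)\ge A-4\kappa's$.
\end{proof}

If $|\delta|\le r^{-2}$, then by \eqref{cont} costs at distance $O(r)$ change by $o(1)$. Lemmas~\ref{rich} and \ref{gates} then remain valid, with the same proofs and the same $\h\cdot$ and $\sigma$, when $a$ is replaced by $a^\delta$.

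The last ingredient is proved in Section~\ref{s3}.

\begin{proposition}\label{memory}
For every $\epsilon>0$ there is $\theta\in(0,\epsilon)$ with the following property. For arbitrarily large $R$ there are $\rho\in[R/2,2R]$ and a random variable $\bar N$ such that, with probability at least $1-\epsilon$,
\[
Q_{p,q}(|N-\bar N|>\epsilon R)\le R^{-3d}\quad\text{for all }p\in2B_{\theta R},\ q\in[\rho v]+2B_{\theta R}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{diff} under \eqref{strong}]
Suppose that the left derivative $u_+$ exceeds the right derivative $u_-$. Put $\bar u=(u_++u_-)/2$ and $u'=(\bar u+u_+)/2$. Apply Proposition~\ref{memory} with $\epsilon$ small in terms of $u_+-u_-$. After replacing $f$ by $-f$ if necessary, we have $\IP(\bar N\le\bar u\rho)\ge1/2$ for arbitrarily large $R$.

Take $\delta=-R^{-2}$, $L=R^C$ and $x=[Lv]$. By Theorem~\ref{scales}(a) for $V+\delta f(V)$, we have $\IE a^\delta(0,x)\le L\alpha_\delta(v)+CL^{1-c}$. If the power defining $L$ is large, concavity gives
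\begin{equation}\label{meanN}
\IE E_{Q^\delta}N\ge\frac{\IE a(0,x)-\IE a^\delta(0,x)}{|\delta|}\ge u_+L-o(L).
\end{equation}
Call a path \emph{deficient} if its displacement $y$ lies in $CB_R$, $\h y\ge R/3$, and $N\le u'\h y$. Let $k(\gamma)$ be the largest number of deficient subpaths of $\gamma$ with disjoint time intervals, truncated at $L/R$.

\emph{There are many deficient subpaths.} Use gates with $2\Lambda r=\rho$ and $r'=\theta R$. Let $\mathcal E$ be the event that the gate is sound and that, for all $p,q$, the non-deficient crossings in $S$ from $p$ to $q$ have weight at most $2R^{-3d}e^{-X_S(p,q)}$. This event has probability at least $0.1$ and is preserved by planting. On it, the same bound holds for the $\delta$-weights with $3$ in place of $2$, since paths with $|N|>CR$ are exponentially negligible. Summing over $p,q$ shows that a non-deficient crossing occurs with $Q^\delta$-probability $o(1)$.

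By Lemma~\ref{rich}, Lemma~\ref{gates}(c) and \eqref{plant}, the expected number of strongly binding gates at which $\mathcal E$ occurs is at least $cL/R$. By Lemma~\ref{gates}(b), a fixed fraction of them have positions $Cr$ apart, and hence disjoint crossings. So
\begin{equation}\label{many}
\IE E_{Q^\delta}k\ge c_0L/R,
\end{equation}
with $c_0>0$ independent of $R$.

\emph{There are few.} Let $\eta>0$. Choose a small $t>0$ with $\alpha_{-t}(v)\ge1-t(u_++\eta)$, and a linear form $h'\le\alpha_{-t}$ with equality at $v$. By concavity, $h'(v)\le1-tu_+$. By strict convexity, $B_R$ lies within $o(R)$ of the line $\IR v$. So the displacement of a deficient path satisfies $h'(y)\le(1-tu_+)\h y+o(R)$.

Fix $\eta'\ll t\eta$. By Lemma~\ref{cg}(a), with probability $1-o(1)$, all $p,q\in\IB(CL)$ satisfy
\begin{align*}
a(p,q)&\ge(1-\eta')\h{q-p}-C\log L,\\
a^{-t}(p,q)&\ge(1-\eta')h'(q-p)-C\log L .
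\end{align*}
Multiply plain weights by $e^{tN}$. Use the first bound on $k$ deficient subpaths and the second on the remaining pieces. The result is at most
\[
\exp\big(-(1-\eta')h'(x)-ctRk+C(k+1)\log L\big),
\]
including the choice of endpoints. Sum over $k$ and divide by $e^{-a^\delta(0,x)}=e^{-L+o(L)}$. With a smaller $c$, we get
\[
E_{Q^\delta}\exp\big((t-|\delta|)(N+cRk)\big)\le\exp\big(t(u_++2\eta)L\big)
\]
with probability $1-o(1)$, where $c$ does not depend on $\eta$. We always have $E_{Q^\delta}|N|\le CL$. Jensen's inequality and \eqref{meanN} now give $\IE E_{Q^\delta}k\le C\eta L/R$. For small $\eta$ this contradicts \eqref{many}.
\end{proof}

\section{Loss of memory of the endpoints}\label{s3}

We prove Proposition~\ref{memory}, with $C\epsilon$ in place of $\epsilon$. Choose $M$ so that $r_i=2^{Mi}$ and $s_i=\sigma(r_i)$ satisfy $s_{i+1}\ge2s_i$. A gate of scale $r_i$ has \emph{rank} $i$, and we write $A_i=A_0s_i$. Let $L=R=r_j$.

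Let $i_*$ be the least rank with $s_{i_*}\ge\epsilon_1\log R$. We take $\epsilon_1$ so small that
\begin{equation}\label{bottom}
\exp(10\kappa s_{i_*})\le R^{1/20}.
\end{equation}
The top rank is $i_0=j-m_0$, where $m_0$ is large in terms of $\epsilon$. Finally, $\theta$ is small in terms of $m_0$. In Lemma~\ref{rich}, $\mathcal E$ will be soundness.

\subsection*{Step 1: the reference path}
Put $y_0=[\Lambda\theta Rv]$ and $s'=\sigma(\theta R)$. For multiples $x$ of $y_0$ with $|x|\le2R$ we have $0\le\IE X(0,x)\le Cs'/\theta$. So one of them has $R\le|x|\le2R$ and $\IE X(0,x-4y_0)\le\IE X(0,x)+Cs'$. The variable
\[
X(0,2y_0)+X(2y_0,x-2y_0)+X(x-2y_0,x)-F
\]
is non-negative and has mean at most $Cs'$.

From now on, $p\in y_0+3B_{\theta R}$ and $q\in x-y_0+3B_{\theta R}$. By Markov's inequality and Theorem~\ref{scales}(b),(d), with probability $1-\epsilon$ the quantities
\[
X(2y_0,x-2y_0)-F,\quad X(0,p),\quad X(p,2y_0),\quad X(x-2y_0,q),\quad X(q,x)
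\]
are at most $C(\epsilon)s'$ for all such $p,q$. For small $\theta$, it follows that every gate $\gc$ whose doors are farther than $C\theta R$ from $0$ and $x$ satisfies
\begin{equation}\label{top}
Q_{p,q}(\text{not pass }\gc)\le e^{s_{i_0}-\Gamma(\gc)}.
\end{equation}
So the walk from $p$ to $q$ passes the binding gates of high rank. We propagate this down to rank $i_*$.

For $i_*<i\le i_0$ put $m=j-i$, $k=\lfloor m^{3/4}\rfloor$ and $\ell_i=\sqrt{Rr_i}$. Sets of positions below are subsets of $[0,|x|]$.

\subsection*{Step 2: binding gates at one of many ranks}
We claim that the set $\mathcal T$ of those $t$ for which $[t,t+\ell_i]$ contains no binding gate of rank in $(i,i+k]$ satisfies
\begin{equation}\label{W}
\IE|\mathcal T|\le CR(\log m)/k .
\end{equation}

Fix a rank $i'$ in this range. Let $\mathcal O$ consist of the sound open gates of rank $i'$ supplied by Lemma~\ref{rich} in the middle fifths of the intervals $[t,t+\ell_i]$, $t\in\mathcal T$. Then $\IE|\mathcal T|\le Cr_{i'}\IE\#\mathcal O+CRe^{-cm}$.

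Plant at $\gc\in\mathcal O$. There are $e^{Cm}$ possible gates, so by Theorem~\ref{scales}(c) we may assume $G^*\le m^Cs_{i'}$. No gap grows by more than $F-F'$, and soundness is a local property. Hence, in $\omega^\gc$, the gate $\gc$ belongs to the following set $\mathcal O'_{i'}$. It consists of the strongly binding gates of rank $i'$ such that every strongly binding gate of rank in $[i'+C\log m,i+k]$ whose position is within $\ell_i/5$ is in fact within $Cr_{i+k}$.

Consider an interval of positions of length $\ell_i/5$. Let $i^\dagger$ be the highest rank in $(i,i+k]$ whose strongly binding gates in this interval span more than $2Cr_{i+k}$; put $i^\dagger=i$ if there is none. The interval contains no member of $\mathcal O'_{i'}$ if $i'\le i^\dagger-C\log m$. By Lemma~\ref{gates}(b), it contains at most $Cr_{i+k}/r_{i'}$ members if $i'>i^\dagger$, and at most $C\ell_i/r_{i'}$ in every case. So
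\[
\sum_{i'}r_{i'}\#\mathcal O'_{i'}\le CR\log m .
\]
Summing \eqref{plant} over the $k$ ranks proves \eqref{W}.

\subsection*{Step 3: going down one rank}
Let $i'\ge i_*$, $|i'-i|\le k$, $n=m^3$ and $\ell_i\le\ell\le n^{2k}\ell_i$. Now let $\mathcal T$ be the set of $t$ such that $[t,t+\ell]$ contains a binding gate $\gb$ of rank $i'+1$, while $[t+2\ell,t+n\ell]$ contains none of rank $i'$. We claim that
\begin{equation}\label{D}
\IE|\mathcal T|\le CR/n .
\end{equation}

Let $t\in\mathcal T$, and plant at a sound open gate $\gc$ of rank $i'$ with position in $[t-2\ell,t-\ell]$. Write $\tau$ for errors bounded by $C\kappa's_{i'+1}$, which is much smaller than $A_{i'}$.

Let $w,w'$ attain $G^*$. By openness, $X(0,w')+X(w',x)\le F+\tau$. By \eqref{order}, most paths from $0$ to $w'$ avoid the doors of $\gb$. Since $\gb$ is binding, at least half of the weight from $w'$ to $x$ passes $\gb$. Lemma~\ref{gates}(a),(c) give
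\[
X'(0,\gb)+X(\gb,x)\le X(0,w)-G^*+X(w',x)+\tau\le F'+\tau .
\]

Let $\ga$ be a sound gate of rank $i'$ with position in $[t+2\ell,t+n\ell]$. Then $\Gamma(\ga)<A_{i'}/4$, so at least half of the weight that does not pass $\ga$ passes $\gb$. By Lemma~\ref{gates}(a),
\[
X^\ga(\gb,x)-X(\gb,x)\le\Gamma(\ga)+\tau .
\]
In $\omega^\gc$, most paths from $0$ to $\gb$ avoid the doors of $\ga$. The two displays therefore give $\Gamma'(\ga)\le\Gamma(\ga)+\tau<A_{i'}/2$.

So in $\omega^\gc$ the gate $\gc$ is strongly binding, and no strongly binding gate of its rank has position in $\pi'(\gc)+[6\ell,(n-1)\ell]$. By Lemma~\ref{gates}(b), there are at most $CR/(nr_{i'})$ such gates. Now \eqref{plant} and Lemma~\ref{rich} give \eqref{D}.

\subsection*{Step 4: anchored gates}
Call a binding gate \emph{anchored} if its rank exceeds $i_0$ by at most $m_0^{3/4}$ and its position lies in $[\epsilon R,|x|-\epsilon R]$. Recursively, a binding gate $\gc$ of rank $i$ is also anchored if there are anchored gates $\ga,\gb$ of rank at most $i+1$ with
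\[
\pi(\gb)-\pi(\ga)\ge R/2,\qquad\pi(\ga)+Cr_{i+1}\le\pi(\gc)\le\pi(\gb)-Cr_{i+1}.
\]

For such a triple, Lemma~\ref{gates}(a) and \eqref{order} give
\begin{equation}\label{ab}
X(0,\ga)+X(\ga,\gb)+X(\gb,x)\le F+9\kappa s_{i+1},
\end{equation}
and hence $X^\gc(\ga,\gb)\ge X(\ga,\gb)+A_i/4-10\kappa s_{i+1}$. Apply Lemma~\ref{gates}(a) twice more. The $Q_{p,q}$-probability of passing $\ga$ and then $\gb$ without passing $\gc$ is at most $e^{-A_i/8}$. Visiting their doors in the opposite order has probability at most $e^{-cR}$. Since $A_{i_*}\ge A_0\epsilon_1\log R$, a union bound and \eqref{top} give
\begin{equation}\label{passall}
Q_{p,q}(\text{pass every anchored gate})\ge1-R^{-5d}.
\end{equation}

Let $\mathcal U(i,\ell)$ be the set of $t$ such that $[t,t+\ell]$ contains an anchored gate of rank at most $i$. We proceed in rounds, starting from $i=i_0$. A round first uses Step~2 to pass from the previous set to $\mathcal U(i+k,\ell_i)$. It then uses Step~3 at most $2k$ times, passing from $\mathcal U(i'+1,\ell)$ to $\mathcal U(i',n\ell)$, until it reaches the rank $\max(i-k,i_*)$. This rank is the next value of $i$.

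As long as the current set has measure at least $3R/4$, each operation removes only the set $\mathcal T$ and margins of length $Re^{-cm}$ at the two extreme anchored gates. The expected loss in a round is at most $CRm^{-3/4}\log m$. There are $O(m^{1/4})$ rounds while $m$ doubles, so the total expected loss is at most $CRm_0^{-1/4}$.

Thus, with probability $1-\epsilon$, the set $\mathcal U(i_*,\ell)$ with $\ell=R^{0.6}$ has measure at least $|x|-C\epsilon R$. Choose a maximal family $\gc_1,\dots,\gc_{n_0}$ of anchored gates of rank $i_*$ whose successive positions differ by at least $\ell$. The intervals of length at most $4\ell$ between them cover all but $C\epsilon R$ of $[0,|x|]$.

\subsection*{Step 5: concentration}
Let $T_0=0$. Let $T_l$ be the first time after $T_{l-1}$ at which the walk is at $\gc_l$ or has position at least $\pi(\gc_l)+\ell/2$.

Call a value $w$ of $S_{T_{l-1}}$ good if, under $Q_{w,x}$, the walk passes $\gc_l$ with probability at least $1/2$ and first visits $\gc_l$ after $T_l$ with probability at most $1/R$. Since the gates are binding and \eqref{order} holds, all values are good outside an event of $Q$-probability $R^{-6d}$. From a good value, Lemma~\ref{gates}(a) shows that $S_{T_l}=\gc_l$ with probability at least $\exp(-5\kappa s_{i_*})$.

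Take two independent paths $\gamma,\gamma'$ with law $Q$, and call $l$ a meeting if they have the same $S_{T_l}$. By \eqref{bottom}, outside probability $3R^{-6d}$, every $R^{0.1}$ consecutive indices contain a meeting. Exchanging the portions between two successive meetings preserves the joint law. So, given the unordered pairs of portions, $N(\gamma)-N(\gamma')$ is a sum with independent symmetric signs.

By \eqref{order}, each term is at most a constant times the position increment of its portion, outside negligible probability. Portions with increment above $R^{0.8}$ lie mostly in the uncovered set, so they contribute at most $C\epsilon R$. The squares of the other terms sum to at most $CR^{1.8}$. By Hoeffding's inequality, a $Q$-median $\bar N$ of $N$ satisfies
\begin{equation}\label{conc}
Q(|N-\bar N|>C\epsilon R)\le R^{-5d}.
\end{equation}

\subsection*{Step 6: changing the endpoints}
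Let $\ga=\gc_1$ and $\gb=\gc_{n_0}$. By \eqref{order}, paths from $0$ or $p$ to $\ga$, and from $\gb$ to $x$ or $q$, have $|N|\le C\epsilon R$ outside exponentially small relative weight. Attach such paths to those from $\ga$ to $\gb$. Then \eqref{conc} and \eqref{ab}, with $s_{i_*}$ in place of $s_{i+1}$, show that the paths from $\ga$ to $\gb$ with $|N-\bar N|>C'\epsilon R$ have weight at most $R^{1-5d}e^{-X(\ga,\gb)}$.

Under $Q_{p,q}$ the walk passes $\ga$ and then $\gb$, by \eqref{passall}. Rerouting it through these two points as in Lemma~\ref{gates}(a) costs a factor at most $R$. It changes $N$ by $o(R)$ outside negligible weight. Hence $Q_{p,q}(|N-\bar N|>C''\epsilon R)\le R^{-3d}$. Translating by $-y_0$ and taking $\rho=\h{x-2y_0}$ completes the proof.\qed

\section{Fluctuations at a regular scale}\label{s4}

In Sections~\ref{s4}--\ref{s6}, constants depend on the model only through the bounds on $\phi$, the shape theorem, and the gap in \eqref{strong}. By \eqref{cont}, these inputs are uniform for small $|\delta|$. In arguments by contradiction, $\delta$ and $\h\cdot$ may vary along the sequence. This gives the uniformity claimed in Theorem~\ref{scales}.

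Put $g(y)=\IE X(0,y)^+$, and extend $g$ to $\IR^d$ by $g(u)=\min_y(g(y)+C|u-y|)$. It is subadditive and Lipschitz, and $\psi(u)\le g(u)\le\psi(u)+o(|u|)$.

With $C_1=20(d+1)^3$, call $(r,s)$ \emph{cheap} if there is $o$ with $|o|\le C_1r$ and $g\le C_1s$ on $o+B(r,s)$. Then $o\in C_1K(r,s)$. Define
\[
\sigma(r)=\inf\{s\ge1:\ (r',s')\text{ is cheap for all }r'\le r,\ s'\ge s\}.
\]
If $z$ is the centroid of a convex body $K$, then $(d+1)z+K-K\subset(d+1)K$. This inclusion and subadditivity give
\begin{equation}\label{sub}
\sigma(r)=o(r),\qquad\sigma(nr)\le n\sigma(r)\quad(n\in\mathbb N).
\end{equation}

A variable is \emph{admissible} at scale $r$ if it is a finite minimum of costs $X_S(p,q)$ with $S\subset\IB(Cr)$. For $|y|\le r$ put $X^\circ(0,y)=X_{\IB(Cr)}(0,y)$. By Lemma~\ref{cg}(a), $X^\circ\le X+1$ outside probability $Ce^{-cr}$, and $\IE(X^\circ-X)\le C$.

\begin{lemma}\label{trials}
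Suppose that $g\le s$ on a segment of length $\ell$, where $s\ge1$. Then, for $|y|\le r$,
\[
\IP\big(X^\circ(0,y)\le-C(s+g(y))\big)\le Cr/\ell .
\]
\end{lemma}

\begin{proof}
Let $p=\IP(X^\circ(0,y)\le-A)$, and suppose that $p\ge Cr/\ell$. Let $o$ be the midpoint of the segment. Choose $\lceil1/p\rceil$ lattice points $z_k$ next to the segment such that the translates $I_k$ of this event are independent. With $x=[2o]+y$,
\[
X(0,x)\le X(0,x)^++\sum_k1_{I_k}\big(X(0,z_k)^++X(z_k+y,x)^+\big)-A1_{\cup I_k}.
\]
Take expectations and use Harris's inequality. We get $0\le C(s+g(y))-A/2$.
\end{proof}

Since $B(r,s)$ contains the segment $[-rv,rv]$, the lemma applies to every cheap pair. Write $\se(H)=CH\log(2+H+\log r)$.

\begin{lemma}\label{dev}
\begin{itemize}
\item[(a)] For $\eta\in(0,1)$ there is $J(\eta)$ with the following property. Let $Y$ be admissible, $A\ge0$, $J\ge1$ and $\IP(Y\le-A)\le e^{-J(\eta)J}$. If $X(p,q)\le Y+\Xi$ with $\Xi\ge0$, then
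\[
\IP\big(Y\le\tfrac12g(q-p)-\eta A-2\IE\Xi-C(\eta)\se(J)\big)\le e^{-J}.
\]
\item[(b)] There is $J_0$ such that, for $|y|\le r$, $H\ge J\ge1$ and $s\ge\sigma(2^{J_0J}r)$,
\begin{gather*}
\IP\big(X(0,y)\le\tfrac13g(y)-s-\se(J)\big)\le e^{-J}+Ce^{-cr},\\
\IP\big(X(0,y)\ge C(H/J)(g(y)+s)+\se(H)\big)\le e^{-H}.
\end{gather*}
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $m$ be a median of $Y$, and put $\Delta'=\eta(m+A)/10+C(\eta)\se(J)$. By Lemma~\ref{gauss}, $\IP(Y\le m-\Delta')\le e^{-J}$ and $\IE(Y-m)^+\le\Delta'$. Since $\IE X(p,q)\ge0$, we have $m\ge-\Delta'-\IE\Xi$. Therefore
\[
g(q-p)\le m^++\Delta'+\IE\Xi\le m+2\Delta'+2\IE\Xi .
\]
Solving for $m$ proves the claim.

(b) Lemma~\ref{trials} gives the hypothesis of (a) for $Y=X^\circ(0,y)$ and $A=C(s+g(y))$. The first bound follows from (a), and the second from Lemma~\ref{gauss}.
\end{proof}

Fix an integer $J_1$ that is a large multiple of $J_0$. For an integer $M\ge1$, call $(r,s,M)$ \emph{regular} if
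\begin{gather*}
\sigma(2^{-kM}r)\le2^{-k}s\quad\text{for all integers $k\ge0$ with }2^{-kM}r\ge1,\\
\sigma(2^{J_1M}r)\le\Lambda_0s,\qquad s\ge(M+\log r)^{5/4}.
\end{gather*}
Below, $r$ and $r/s$ are large, and $o(\cdot)$ refers to this limit. Constants may depend on $\Lambda_0$ but not on $M$. Regularity implies $(\log r)/M=O(\log s)$, and it persists for $(Cr,C's,M)$. Put $B=B(r,s)$ and $B_0=B(r/300,s)$.

\begin{lemma}\label{chain}
Let $(r,s,M)$ be regular, $k\ge0$ and $1\le\mu\le r$. There are maps $p\mapsto p^\pm$ on the sites of $\mu B$, each with at most $C(\mu2^{kM})^d$ values, and a vector $o$, with the following properties. The vectors $p-p^-$, $p^+-p$ and $o$ lie in $CK(2^{-kM}r,2^{-k}s)$, and
\[
g(o)\le C2^{-k}s,\qquad g(q-p+o)\le g(q^+-p^-)+C2^{-k}s .
\]
The variable $\Xi=\max_p(X(p^-,p)^++X(p,p^+)^+)$ is at most
\[
C(k+1+\log\mu)(2^{-k}+o(1))s,
\]
both in mean and outside probability $2^{-M-2}/\mu$.

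There are also $p_0,p_1\in CB$ with $g(p_1-p_0)\le Cs$ such that, with probability at least $1-2^{-M}$, both $X(p_0,q)$ and $X(q,p_1)$ are at most $Cs$ for all $q\in4B$.
\end{lemma}

\begin{proof}
For the $l\ge k$ with $2^{-lM}r\ge1$, put $B^l=B(2^{-lM}r,2^{-l}s)$. Let $o_l$ be its offset as a cheap pair, and choose a net for $B^l$. Starting from $p$, move successively to the nets for decreasing $l$, each time subtracting a vector in $o_l+B^l+O(1)$. The last point is $p^-$. Adding such vectors defines $p^+$.

Put $o=4\sum_lo_l$. The bodies are symmetric, so $q-p+o-(q^+-p^-)$ is a sum of two vectors from each $o_l+B^l+O(1)$. This proves the deterministic claims.

Since $B\subset2^{lM}B^l$, a volume bound leaves $C(\mu2^{(l+1)M})^d$ possible links with index $l$. Apply Lemma~\ref{dev}(b) to each of them, with $J=M$ and $H\ge C((l+1)M+\log\mu)$, and sum over $l$. The errors $\se(H)$ add up to $o(s)$.

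For the last claim, take $k=0$. Join $p_0$ to every $q^-$, and every $q^+$ to $p_1$, using a cheap pair $(Cr,Cs)$ and Lemma~\ref{dev}(b).
\end{proof}

This proof does not need $r/s$ to be large.

Let $\mathcal S_r$ be the event that the killed walk from any point of $\IB(r/50)$ leaves $\IB(r/10)$ with probability at most $e^{-r/15}$, and that $\IB(r/10)$ contains a site with $\xi\ge0$. It fails with probability at most $Ce^{-cr}$.

\begin{lemma}\label{tails}
Let $(r,s,M)$ be regular and $D_\mu=B(r,\mu s)$. For $\mu_0\le\mu\le4r/s$ there are events $E_\mu$, determined by $V$ on $D_\mu$, with $\IP(E_\mu)\le\exp(-M\mu^c)$. Off $E_\mu$ we have $G(D_\mu)\le\mu s/100$. If $\mu$ is dyadic, $\mathcal S_r$ holds, and $E_{\mu'}$ fails for all dyadic $\mu'\ge\mu$, then
\begin{equation}\label{low}
X(p,q)\ge cs\|q-p\|_B-\mu s
\end{equation}
whenever $p,q\in\IB(r/50)$ and one of them lies in $3B_0$.
\end{lemma}

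\begin{proof}
Apply Lemma~\ref{chain} with $\mu^{1-c}s$ in place of $s$ and a large constant $k$. Note that $D_\mu\subset\mu^cB(r,\mu^{1-c}s)$. Apply Lemma~\ref{dev}(b) to all pairs $(p^-,q^+)$, with $J=C(M+c\log\mu)$. If $c$ is small, \eqref{sub} gives $\sigma(C2^{J_0J}r)\le C\mu^{1/2}s$. After decreasing $c$, we have with probability at least $1-2^{-M}$
\begin{equation}\label{U}
X(p,q)\ge\tfrac13\psi(q-p+o)-\mu^{1-c}s\qquad(p,q\in D_\mu),
\end{equation}
where $o\in K(r/20,\mu s/4)$. So $\IP(G(D_\mu)\ge\lambda)\le2^{-M}$ for $\lambda=2\mu^{1-c}s$.

Now reveal $D_\mu$ in order of height. Let $t_0=-\infty$, and let $t_{i+1}$ be the first $t$ at which the part of $D_\mu$ with heights in $(t_i,t]$ has gain at least $\lambda$. By independence, $\IP(t_n<\infty)\le2^{-nM}$. Suppose that $t_n=\infty$. Every path contains disjoint subpaths that cross the successive open slabs within its range of heights, and its remaining pieces have non-negative plain cost. So $G(D_\mu)\le n(\lambda+C\log r)$. This proves
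\[
\IP(G(D_\mu)\ge\mu s/100)\le\exp(-cM\mu^c).
\]

Let $Y$ be the minimum of $X_{D_\mu}(p,w)$ and $X_{D_\mu}(w,p)$ over $p,w\in\IB(r/10)$ with $p\in\frac14D_\mu$ and $w\in D_\mu\setminus D_{\mu/2}$. Here $w-p\notin\frac14D_\mu$, so $\psi(\pm(w-p)+o)>\mu s/4$. By \eqref{U}, $Y$ has a median of at least $\mu s/20$. Since $Y\ge-G(D_\mu)$, Lemma~\ref{gauss} gives $\IP(Y\le\mu s/40)\le\exp(-cM\mu^c)$. Let $E_\mu$ be the union of the two events just estimated.

To prove \eqref{low}, classify the paths in $\IB(r/10)$ by the least dyadic $\mu'\ge\mu$ such that they stay in $D_{\mu'}$. For $\mu'=\mu$ their cost is at least $-\mu s/100$. For $\mu'>\mu$ it is at least $\mu's(1/40-1/100)-C\log r$. In both cases $\|q-p\|_B\le2\mu'$. On $\mathcal S_r$, the paths that leave $\IB(r/10)$ cost at least $r/40$.
\end{proof}

The next proposition says that, if large gains are rare, then all relevant vectors are much cheaper than $s$.

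\begin{proposition}\label{alex}
Let $(r,s,M)$ be regular and $\epsilon\in(0,1)$. Let $J=J_2M$, where $J_2$ is a sufficiently large constant depending on $\epsilon$. Consider two cases.
\begin{itemize}
\item[(a)] $B'=B_0$ and $\mathcal K=K(r,s)/\epsilon$.
\item[(b)] $M$ is fixed, $\chi\le\psi$ is a linear form, and $\bar\chi=\max_{B_0}\chi$ satisfies $s=o(\bar\chi)$. Here $B'=B_0\cap\{|\chi|\le e^{-2J}\bar\chi\}$, and $\mathcal K$ is a subset of $K(r,s)$ on which $\chi=o(\bar\chi)$.
\end{itemize}
If $\IP(G(3B')\ge s/\epsilon)\le e^{-J}$, then there is $o'\in\epsilon K(2^{-M}r,s)$ with
\[
g(o'+u)\le16d(d+1)\psi(u)+\epsilon s\qquad(u\in\mathcal K).
\]
\end{proposition}

\begin{proof}
We choose successively $s_0/s$ small, $\eta$ small, $k$ large and $J_2$ large.

\emph{Good cells.} Put $S=3B'$ and use Lemma~\ref{chain}. For each value of $(p^-,q^+)$, apply Lemma~\ref{dev}(a) to the minimum of $X_S(p,q)$ over the pairs with that value. Outside probability $e^{-cJ}$, we obtain
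\begin{equation}\label{fine}
X_S(p,q)\ge\tfrac12g(q-p+o)-\eta s\qquad(p,q\in S).
\end{equation}
In case (b), use Lemma~\ref{chain} again with a much larger $k$, together with Lemma~\ref{dev}(b). Outside probability $e^{-J}$, we obtain
\begin{equation}\label{crude}
\chi(q-p)\le3X_S(p,q)+\eta e^{-2J}\bar\chi\qquad(p,q\in S).
\end{equation}
Take a net for $B'$, and partition $\IZ^d$ into cells contained in the sets $\gc+B'$. A cell is good if the translates of \eqref{fine}, of $\mathcal S_r$ and, in case (b), of \eqref{crude} hold.

\emph{Decomposition.} Let $x=[nu]$, with $n\to\infty$. Cut a path from $0$ to $x$ into pieces as follows. If the current point $z$ lies in a bad cell, the next piece is a \emph{jump}, which ends just after the last visit to that cell. Otherwise, follow the path until one of the following happens:
\begin{enumerate}
\item some increment $q-p$ of the piece has $g(q-p+o)>s_0$;
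\item the piece leaves $z+B_0$;
\item the piece leaves $z+B'$ without leaving $z+B_0$.
\end{enumerate}
Let $n_1,n_2,n_3$ count these pieces, let $n_4$ count the jumps, and let $\bar n$ be the total.

Assign to a jump its unrestricted cost. Assign to any other piece its cost in $\gc+S$, splitting pieces of the first kind at $p$. There are at most $r^{C\bar n}$ skeletons with $\bar n$ pieces. Consecutive jumps create no loop factor, by \eqref{visit}, and \eqref{loops} bounds all the other loop factors. So some path has total assigned cost at most $X(0,x)+C\bar n\log r$.

\emph{Counting.} Jumps use distinct cells, and the skeleton has length at most $C\bar n$ in $\|\cdot\|_{B'}$. By Lemma~\ref{peierls}, almost surely $n_4\le e^{-cJ}\bar n$ for large $n$. The same lemma shows that $E_\mu$ occurs at no more than $C(\mu e^{2J})^d\exp(-M\mu^c/d)\bar n$ jumps, and that $\mathcal S_r$ fails at no more than $e^{-cr}\bar n$ jumps. Use \eqref{low} with $\mu$ a large power of $J_2$, and sum over larger dyadic $\mu$. The jumps then cost at least $-\eta s\bar n$ in total.

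In case (a), $n_3=0$. In case (b), write $y_l$ for the displacements of the pieces. Since $\sum|\chi(y_l)|\le2\sum\chi(y_l)^++|\chi(x)|$, the bound \eqref{crude} gives $n_3\le C\eta(\bar n+n)$.

By \eqref{fine}, $s_0n_1/2\le X(0,x)+C\eta s\bar n$. A piece that is not a jump has $\psi(y_l+o)\le2s_0$. Hence its height is at least $-\eta r$, and at least $r/400$ if it is of the second kind. So $n_2\le C|x|/r+C\eta\bar n$. Since $X(0,x)=n\psi(u)+o(n)$, we conclude that
\[
\bar n\le m_un,\qquad m_u=\lceil4\psi(u)/s_0+C/\epsilon\rceil .
\]

\emph{Convexity.} We can now write $u=m_u\bar y+u'$, where $\bar y$ is a convex combination of $0$ and the displacements of the pieces other than jumps. The remainder $u'$ lies in $Cm_ue^{-cJ}B\subset B(2^{-kM}r,2^{-k}s)$. By Carath\'eodory's theorem, $\bar y$ is a sum of $d+1$ vectors $\lambda_ly_l$ with $\lambda_l\in[0,1]$.

The theorem of Stromquist and Woodall \cite{SW85} states that, for $q$ non-atomic probability measures on an interval and $\lambda\in[0,1]$, some union of at most $q$ intervals has measure $\lambda$ under each of them. Apply it to the $2d$ coordinate variations of a linearly interpolated piece. Then $\lambda_ly_l$ is a sum of $2d$ increments $w$ of that piece, and each has $g(w+o)\le s_0+C$.

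Let $m=\max_{\mathcal K}m_u$ and $o'=2d(d+1)mo+o_k$, where $o_k$ is the offset of the cheap pair $(2^{-kM}r,2^{-k}s)$. Subadditivity gives
\[
g(o'+u)\le4d(d+1)m_us_0+Cm2^{-k}s,
\]
which proves the proposition.
\end{proof}

If $s=\sigma(r)$, the conclusion in case (a) would make $(r',s')$ cheap for all $r'\in[2^{-M}r,r]$ and $s'\in[s/2,s]$. Together with regularity, this would give $\sigma(r)\le s/2$. Hence, whenever $(r,\sigma(r),M)$ is regular,
\begin{equation}\label{inst}
\IP\big(G(3B_0)\ge A_0\sigma(r)\big)\ge e^{-C(A_0)M}\qquad\text{for every }A_0 .
\end{equation}

\section{The key environment estimate}\label{s5}

We show that a region with gain $A$ forces the energy scale to exceed $A$ by a large factor at a larger length. Otherwise the region could be inserted at any of $2^J$ places along a path, and the place could almost be read off from the resulting environment. These nearly disjoint events would have total probability greater than one.

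\begin{proposition}\label{key}
There is $\eta_0>0$ such that no sequence of $(r,\tau,A,J,y_0,D)$, with $r,J\to\infty$ and $\bar D\cup\{y_0\}\subset\IB(r)$, has all of the following properties.
\begin{itemize}
\item[(i)] $\log r=o(\tau)$, $\tau=o(r)$, $g(y_0)\le\tau\le\eta_0A$ and $J=O(A)$.
\item[(ii)] With probability $1-o(1)$, for all $q\in\bar D\cup\{0,y_0\}$ and $w\in\IB(5r)$, we have $X(0,q),X(q,y_0)\le\tau$ and $X(q,w),X(w,q)\ge-\tau$.
\item[(iii)] $\IP(G(D)\ge A)\ge2^{-J/2}$.
\item[(iv)] $\sigma(8^Jr)\le J^{1/3}A$, and with probability $1-o(1)$ we have $X(0,w),X(w,0)\ge-J^{1/3}A$ for all $w\in\IB(4^Jr)$.
\item[(v)] Either $J=o(A)$, or else $\tau=o(A)$ and $\IE e^{-X_D(p,p')}\ge e^{cA}$ for some $p,p'\in D$ with $\h{p'-p}\le A/40$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\eta=1/20$. A range of heights in a subscript denotes the corresponding slab.

\emph{Step 1: a slab.} Let $e$ be a unit lattice vector of maximal height, and let $k=\lceil5\tau/\h e\rceil$. Put $y=y_0+2ke$ and $\rho=\h y$, and translate $D$ by $ke$. By (ii), a connection to or from $\bar D$ that leaves the height range of its endpoints by $3\tau$ costs at least $2\tau-C\log r$. So, with $\Sigma=\{0\le\h\cdot\le\rho-\h e\}\cap\IB(6r)$ and $\eta_0$ small, with probability $1-o(1)$,
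\begin{equation}\label{access}
X_\Sigma(0,q)\le\eta A,\qquad X_\Sigma(q,y)\le\eta A\qquad(q\in\bar D).
\end{equation}
In fact these costs are $O(\tau)$. By (iii), $A\le\rho$.

To \emph{insert a slab at height $t$} means to translate the environment at heights $\ge t$ by $y$ and to fill the gap with independent potentials. This preserves the law.

\emph{Step 2: a target.} Let $R=2^J\rho$. The offset of the cheap pair $(4R,\sigma(4R))$ gives a point $x_0$ with $\h{x_0}\ge3R$, $|x_0|\le CR$ and $g(x_0)\le CJ^{1/3}A$. By (iv), the medians of $X(0,x_0+ly)$ for $l\le J^{2/5}$ are at least $-J^{1/3}A$. So for some $x=x_0+ly$ the median decreases by at most $o(A)$ from $x$ to $x+y$.

We have $g(x)\le CJ^{2/5}A$. Lemma~\ref{trials}, and Lemma~\ref{gauss} with $H=\log J$, show that both costs lie within $o(A)$ of their medians. So there is a number $m=O(J^{2/5}A)$ such that, in probability,
\begin{equation}\label{target}
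F:=X(0,x)=m+o(A),\qquad X(0,x+y)\ge m-o(A).
\end{equation}

\emph{Step 3: heavy points.} Sample a path from $Q=Q_{0,x}$, and let $z_t$ be its first point of height at least $t$. Use Lemma~\ref{cg}(b) with $b\to\infty$ slowly. For a suitable $t_0\in[0,\rho)$, an expected fraction $1-o(1)$ of the heights in $\mathcal T=\{t_0+l\rho:1\le l\le2^J\}$ are clean. Put
\[
\sL_t(z)=X_{<t}(0,z),\qquad\sR_t(z)=X_{\ge t}(z,x),\qquad\sM_{s,t}(p,z)=X_{[s,t)}(p,z).
\]
Replacing the short portion at a clean height by a fixed path gives
\begin{equation}\label{clean}
\nu_t(z):=Q(z_t=z,\ t\text{ clean})\le e^{F-\sL_t(z)-\sR_t(z)+o(A)}.
\end{equation}
The analogous bound holds for two clean heights.

Call $t$ \emph{good} if it is clean and $\nu_t(z_t)\ge e^{-\eta A}$. We claim that a height is clean but not good with probability $o(1)$. If $J=o(A)$, this holds because only $CR^d=e^{o(A)}$ points matter.

In the other case, put $\zeta=\min(e^{-X_\Sigma(0,y)},e^{\eta A/2})$. By (v) and Harris's inequality, $\IE\zeta\ge e^{cA/2}$. Suppose that, with probability bounded below, the points with $\nu_t(z)<e^{-\eta A}$ carry mass bounded below. Keep one residue class of them, so that the translates $\zeta_z$ in a slab inserted at $t$ are independent. It can be chosen with mass $e^{-o(A)}$. By Chebyshev's inequality, $\sum_z\nu_t(z)\zeta_z\ge e^{cA/3}$ with conditional probability at least $1/2$. By \eqref{clean}, the new environment then has $X(0,x+y)\le F-cA/4$. This contradicts \eqref{target} and proves the claim.

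Call two good heights $s<t$ \emph{linked} if
\begin{equation}\label{linked}
\sL_s(z_s)+\sM_{s,t}(z_s,z_t)+\sR_t(z_t)\le m+5\eta A .
\end{equation}
Each good height has at most $e^{\eta A}$ possible points. So, when $F\le m+\eta A$, a given pair is good but not linked with $Q$-probability at most $e^{-\eta A}$.

\emph{Step 4: flat scales.} For good $t$ put
\[
U_i(t)=\sL_t(z_t)+\inf_qX_{[t,t+2^i\rho)}(z_t,q),
\]
where $q$ ranges over the slab. This is nonincreasing in $i$. By (iv) and \eqref{clean}, $|U_i(t)|\le CJ^{2/5}A$ for $i\le J$, outside an event of probability $o(1)$.

Let $n=\lceil\log_2J\rceil$. Call $i\in[2,J-n-4]$ \emph{flat} for $t$ if some good $s=t-l2^{i+2}\rho$, with $1\le l\le2^n$, is linked to $t$ and satisfies
\begin{equation}\label{flat}
U_{i+n+2}(s)\ge U_{i-2}(t)-2\eta A .
\end{equation}

Split each progression of step $2^{i+2}\rho$ in $\mathcal T$ into blocks of $2^n$ terms. Match each good $t$ to the previous good $s$ in its block with the same value of $\lfloor U_{i-2}/(\eta A)\rfloor$. This matching is injective and omits $O(J^{2/5})$ heights per block. For each $s$, monotonicity leaves only $O(nJ^{2/5})$ values of $i$ with $U_{i+n+2}(s)<U_{i-2}(s)-\eta A$. Finally, $2^ne^{-\eta A}\to0$.

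So an expected fraction $1-o(1)$ of the heights in $\mathcal T$ are good and have $J-o(J)$ flat scales. For each $t$ at which the environment admits such a path, select one by a fixed measurable rule.

\emph{Step 5: marks.} Now start from an i.i.d.\ environment. For each $t\in\mathcal T$, regard it as the result of inserting a slab at $t$, and make the selection above in the environment with that slab deleted. Write $z$ for the selected point, $\sL,\sR,U_i$ for its data, and $D_t=z+D$. Call $t$ a \emph{mark} if the selection exists and:
\begin{itemize}
\item[(M1)] $X_{D_t^c}(0,x+y)\ge m-\eta A$, and $\sL+X_{D_t^c}(q,x+y)\ge m-2\eta A$ for all $q\in\bar D_t$;
\item[(M2)] $G(D_t)\ge A$, and the translate of \eqref{access} by $z$ holds.
\end{itemize}

The point $z$ is independent of the slab. Condition (M1) follows from \eqref{access} and \eqref{target}, and it does not involve the potential on $D_t$. Both events in (M2) are decreasing. By Harris's inequality on $D_t$ and (iii),
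\begin{equation}\label{marks}
\IE\,\#\{\text{marks}\}\ge(1-o(1))\,2^{J/2}.
\end{equation}

\emph{Step 6: marks exclude one another.} The \emph{type} of a mark consists of its set of flat scales and the monotone sequence $\lfloor U_i/(\eta A)\rfloor$. There are $2^{o(J)}$ types. We claim that two marks $t_1<t_2$ of the same type cannot have $t_2-t_1\in[2^i\rho,2^{i+1}\rho)$ with $i$ flat.

Suppose that they do, and index their data by $1$ and $2$. Let $s<t_1$ and $p=z_s$ witness the flatness of $i$ for $t_2$. Put $\sM=\sM_{s,t_2}(p,z_2)$ and $\sR'=X_{\ge t_2}(z_2,x+y)$. By (M2), $\sR'\le\sR_2-A+2\eta A$. So \eqref{linked} gives
\[
\sL_s(p)+\sM+\sR'\le m-A+7\eta A .
\]
By (M1) for $t_1$, most of the weight in $\sM$ must visit $D_{t_1}$. Cut these paths just after their last visit. For some $q\in\bar D_{t_1}$,
\[
X_{[s,t_2)}(p,q)+X_{D_{t_1}^c}(q,z_2)\le\sM+\eta A .
\]
The second part of (M1) now gives
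\[
\sL_s(p)+X_{[s,t_2)}(p,q)\le\sL_1-A+10\eta A .
\]

Continue from $q$ to $z_1+y$ at cost at most $\eta A$. Then follow the paths that define $U_{i-2}$ for $t_1$; they stay below height $t_2$. Comparing with \eqref{flat} for $t_2$, we obtain
\[
U_{i-2}(t_2)-2\eta A\le U_{i-2}(t_1)-A+11\eta A .
\]
Thus the two values differ by at least $7\eta A$, although the types agree. This proves the claim.

Consider a set of marks of one type with diameter less than $2^{i+1}\rho$. If $i$ is flat, its diameter is less than $2^i\rho$. In any case it splits into two sets of diameter less than $2^i\rho$. So each type has at most $2^{o(J)}$ marks, which contradicts \eqref{marks}.
\end{proof}

\section{Proofs of the scale estimates}\label{s6}

\begin{proof}[Proof of Theorem~\ref{scales}]
\emph{Step 1: $\sigma(r)\ge c(\log r)^{4/3}$.} By \eqref{strong}, there are $n_1$ and $b$ such that $\IE\exp(-X_{\IB(b)}(0,y))\ge e^2$ for all lattice points $y$ within a fixed distance of $n_1v$. Each of these costs is at most $-1$ with probability bounded below.

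Let $D$ be a neighborhood of width $Cb$ of the segment $[0,nv]$. Take $y_0=[nv]$, $r=2n$, $A=cn$ and $J=\lceil Cn\rceil$. Concatenation and Harris's inequality give (iii) and the second alternative of (v) in Proposition~\ref{key}. The shape theorem gives (i) and (ii) with some $\tau=o(n)$.

If $\sigma(2^{C'n})\le c'n^{4/3}$, with $C'$ large and $c'$ small, then Lemma~\ref{dev}(b) and a union bound give (iv). So this inequality fails for all large $n$.

\emph{Step 2: the lower bound in (a).} Call $n\ge1$ a record if $2^{-n}\sigma(2^{nM})\ge2^{-l}\sigma(2^{lM})$ for $0\le l\le n$. For large $M$, Step~1 shows that $1$ is a record. We claim that, for large $M$, every record is followed by another within $M$ steps.

Otherwise take a sequence of counterexamples with $M\to\infty$. Put $r=2^{nM}$ and $s=\sigma(r)\ge c2^nM^{4/3}$. For each fixed $k\ge0$, the triple $(2^{kM}r,2^ks,M)$ is regular with $\Lambda_0=2^{J_1}$.

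Apply Proposition~\ref{key} at scale $Cr$, with $D=3B_0-p_0$ and $y_0=p_1-p_0$ from Lemma~\ref{chain}. Take $\tau=Cs$, $A=\tau/\eta_0$, and $J$ a large constant times $M$. Property (ii) follows from Lemmas~\ref{chain} and \ref{tails}, and (iii) from \eqref{inst}. Lemma~\ref{tails} for the larger triples bounds the quantities in (iv) by $O(s)$, which is $o(J^{1/3}A)$. Finally, $J=o(A)$. This contradiction proves the claim.

Hence $\sigma(\rho r)\ge c\rho^c\sigma(r)$. We now fix $M$ so that $(r,\sigma(r),M)$ is regular for all large $r$. Part (c) follows from \eqref{inst} and Lemma~\ref{tails}, applied at scales comparable to $r$.

\emph{Step 3: part (b).} We first find $\epsilon_2>0$ with the following property. If $|y|=r$ is large, $s=\sigma(r)$ and $\psi(y)\le\epsilon_2s$, then $\psi\le s$ on $y+\epsilon_2B_r$.

Suppose that this fails along a sequence with $\epsilon_2\to0$ and $r\to\infty$. Then there are $u\in\epsilon_2B_r$ and a linear form $\chi\le\psi$ with $\chi(y+u)>s$. It follows that $s+|\chi(y)|=o(\bar\chi)$.

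Let $B'$ be as in Proposition~\ref{alex}(b). The set $6B_0$ contains $ce^{2J}$ disjoint lattice translates of $3B'$. By (c), $\IP(G(6B_0)\ge s/\epsilon)\le1/2$ for small $\epsilon$. By independence, $\IP(G(3B')\ge s/\epsilon)\le e^{-J}$. The proposition then gives $g\le2\epsilon s$ on a translate of the segment $[0,y]$. By subadditivity, $g\le2s$ on a segment of length $\lfloor1/\epsilon\rfloor r$.

Lemma~\ref{trials} now gives $\IP(X^\circ(p_0,p_1)\le-Cs)\le C\epsilon$. But \eqref{inst}, Lemma~\ref{chain} and Harris's inequality bound this probability below, independently of $\epsilon$. This is a contradiction.

Statement (b) is homogeneous, and it is trivial unless $s/|y|$ is small. By \eqref{sub}, every small ratio lies within a factor $2$ of $\epsilon_2\sigma(r)/r$ for some large $r$. So (b) follows.

\emph{Step 4: the bound on $g$, and part (d).} Let $r=|y|$ and $s=C\sigma(r)+\psi(y)$. The bound $g(y)\le Cs$ is trivial unless $s/r$ is small. If the constant in $s$ is large, Lemma~\ref{tails} verifies the hypothesis of Proposition~\ref{alex}(a) for $(r,s,M)$. By (b), $\psi(y-o')\le Cs$. So $g(y)\le Cs$.

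For (d), use Lemma~\ref{chain} with $k$ large in terms of $\mu$. If $\psi(q-p)\le\mu\sigma(r)$, then (b) gives $g(q^--p^+)\le C\mu\sigma(r)$. Now use $X(p,q)\le X(p^+,q^-)+2\Xi$ and Lemma~\ref{dev}(b). If $X(p,q)\le\mu\sigma(r)$, then $X(p^-,q^+)\le\mu\sigma(r)+2\Xi$. Lemma~\ref{dev}(b) bounds $\psi(q^+-p^-)$, and (b) then bounds $\psi(q-p)$.

\emph{Step 5: chains.} By \eqref{visit} and a union bound, on the shape event any $p,q\in\IB(CL)$ are joined by a \emph{near-geodesic}. This is a path such that, for all points $z_0,\dots,z_n$ on it in order,
\begin{multline}\label{geo}
X(p,z_0)+\sum_iX(z_i,z_{i+1})+X(z_n,q)\\
\le X(p,q)+C\log L+C\sum_i\log(2+|z_{i+1}-z_i|).
\end{multline}
Let $r\gg\log L$ and $s=\sigma(r)$. Take the first points at which $a(p,\cdot)$ reaches successive values $r/300$ apart. By \eqref{geo}, their mutual distances are at least $cr$, and consecutive ones are at most $r/100$ apart. Call any sequence with these two properties a \emph{chain}. For a chain with at most $n$ steps, put
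\[
\mathcal L=n+\sum_i\|z_{i+1}-z_i\|_{B_r}.
\]

We claim that, outside probability $Ce^{-n^c}$, every such chain starting in $n^{20}B_r$ satisfies
\begin{equation}\label{sum}
\sum_iX(z_i,z_{i+1})\ge cs\mathcal L-Cns,\qquad\sum_iX(z_i,z_{i+1})^-\le Cs\mathcal L .
\end{equation}
Indeed, use Lemma~\ref{peierls} for each dyadic value of $\mathcal L$ and each starting cell. For dyadic $\mu\le\mathcal L^{1/4}$, the event $E_\mu$ occurs at no more than $C(e^{-\mu^c/d}\mathcal L+\sqrt{\mathcal L})$ points of the chain. By a union bound, it occurs at none of them for larger $\mu$. Now sum \eqref{low}.

\emph{Step 6: the upper bound in (a).} Apply \eqref{sum} to near-geodesics between points of $B_{nr}\subset nB_r$. For fixed $n$ and large $r$, we get $G(B_{nr})\le Cn\sigma(r)$ outside probability $Ce^{-n^c}$. Compare this with (c) for $A_0=2C$. If $n$ is large, then $\sigma(nr)\le n\sigma(r)/2$ for all large $r$. Iterating completes the proof.
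\end{proof}

\begin{proof}[Proof of Lemma~\ref{rich}]
The connections required for soundness come from Theorem~\ref{scales}(b),(d). The two bounds on crossings come from \eqref{low} at scale $Cr$.

Put $n=\ell/r$. Let $z_t$ be the first point of position at least $t$ on a near-geodesic from $0$ to $x$. Let $\mu'$ be a small power of $n$. Use Markov's inequality for $F$, and \eqref{low} at scale $CL$. Outside probability $Cn^{-c}$, we have $|F|\le\mu'\sigma(L)$, and the near-geodesic lies in $C\mu'B_L\subset(L/r)^{5/2}B_r$.

By Theorem~\ref{scales}(c) and a union bound, we may also assume that its increments of length $O(\ell)$ cost at least $-\mu'\sigma(\ell)$. Sum \eqref{geo} over consecutive intervals of length $\ell$. The set of $t$ with $X(z_t,z_{t+\ell})>ns$ then has measure at most
\[
CL\,\mu'\sigma(\ell)/(ns)\le CLn^{-c},
\]
by Theorem~\ref{scales}(a). For $|\delta|\le r^{-2}$, the additional cost of $C|\delta|$ per unit length affects neither this bound nor the inclusion in $(L/r)^{5/2}B_r$.

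We show that the remaining intervals are rich. Take a chain along such an interval at scale $\hat r=Kr$, where $K$ is a large constant, and put $\hat s=\sigma(\hat r)$. The estimate above holds at this scale too. By \eqref{sum}, both $\mathcal L$ and $\sum|X(z_i,z_{i+1})|/\hat s$ are at most $C\ell/\hat r$. So at $90\%$ of the points $z_i$, both adjacent steps have $B_{\hat r}$-norm at most $C$ and cost at most $C\hat s$ in absolute value. These constants do not depend on $K$.

By Lemma~\ref{peierls}, any event that depends on a ball of radius $C\hat r$, and whose probability is close enough to $1$, occurs near most of the $z_i$. First apply this to the local form of Theorem~\ref{scales}(d). Using (d), then (b), then (d) again, we find $c_1>0$ such that
\[
X(z_{i-1},q)\le C\hat s,\qquad X(q,z_{i+1})\le C\hat s\qquad(q\in z_i+c_1B_{\hat r}).
\]
By \eqref{geo}, every gate of scale $r$ whose doors and their neighbors lie in $z_i+c_1B_{\hat r}$ is open.

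If $K$ is large, Theorem~\ref{scales}(a) shows that this set contains arbitrarily many gates at which the translates of $\mathcal E$ are independent. So, with probability close to $1$, one of these translates occurs. A second application of Lemma~\ref{peierls} shows that this happens at half of the points $z_i$. Hence the interval is rich.
\end{proof}

\appendix
\section{}

\begin{lemma}\label{peierls}
Let $B$ be a symmetric convex body, and take a net for it. For each point $\gc$ of the net, let $E_\gc$ be an event of probability at most $p$ that depends on $V$ in a set $S_\gc$. Fix a starting point and $\mathcal L\ge n\ge1$. With probability at least $1-2^{-n}$, no sequence of $B$-length at most $\mathcal L$ from that point contains $Cp^{1/d}\mathcal L+n$ net points with disjoint sets $S_\gc$ at which $E_\gc$ occurs. Here $C=C(d)$.
\end{lemma}

\begin{proof}
A volume bound gives $\sum_\gc e^{-t\|\gc-z\|_B}\le Ct^{-d}$ for $t\le2$. Taking $t=k/\mathcal L$, there are at most $(C\mathcal L/k)^{dk}$ sequences of $k$ distinct net points with length at most $\mathcal L$. Each succeeds with probability at most $p^k$. The product is at most $2^{-k}$ when $k\ge Cp^{1/d}\mathcal L$.
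\end{proof}

For events of bounded range, we apply the lemma after extracting a separated subfamily. For a connected set, we apply it to a path that runs around a spanning tree.

Call a height $t$ \emph{clean} for a path if the portion between its first visit to $\{\h\cdot\ge t\}$ and its last visit to $\{\h\cdot<t\}$ has diameter at most $b$.

\begin{lemma}\label{cg}
Let $\epsilon>0$.
\begin{itemize}
\item[(a)] Outside probability $Ce^{-cr}$, the killed walk from $0$ leaves $\IB(r)$ with probability at most $e^{-(1-\epsilon)r}$.
\item[(b)] For large $b$, if $|x|\to\infty$ and $\psi(x)=o(|x|)$, the heights in $[0,\h x]$ that are not clean eventually have mean measure at most $\epsilon|x|$ under $\IP$ and $Q_{0,x}$.
\end{itemize}
\end{lemma}

\begin{proof}
We prove this with $C\epsilon$ in place of $\epsilon$. Call a cube of side $l$ good if, from each of its sites, the killed walk reaches distance $l$ with probability at most $e^{-(1-\epsilon)l}$. By the shape theorem, this has probability tending to $1$ as $l\to\infty$.

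Form the skeleton of successive exits from balls of radius $l$. Let $n_g$ count its steps from good cubes, and let $n_b$ count the distinct bad cubes that contain its points. The plain weight of $\{n_g\ge n\}$ is at most $e^{-(1-\epsilon)ln}$. The cubes near the skeleton form a connected set of size at most $C(n_g+n_b+1)$. By Lemma~\ref{peierls}, for large $l$ and outside probability $Ce^{-cr}$, every path has $n_b\le\epsilon(n_g+r/l)$. Leaving $\IB(r)$ requires $(l+C)(n_g+1)+Cln_b\ge r$. This proves (a).

In (b), with probability tending to $1$ we have $(l+C)n_g\le(1+C\epsilon)\h x$ and $ln_b\le C\epsilon|x|$. Every height in $(0,\h x)$ is crossed by the skeleton. So, outside a set of measure $C\epsilon|x|$, a height $t$ has three properties. No bad cube of the skeleton has height within $Cl$ of $t$. The heights $t\pm2l$ are each crossed exactly once. At most $1/\epsilon$ skeleton points have height within $4l$ of $t$. Such a height is clean with $b=Cl/\epsilon$.
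\end{proof}

\begin{lemma}\label{gauss}
Let $Y$ be admissible at scale $r$, with median $m$. Suppose that $\IP(Y\le m-\Delta)\le e^{-J}$, where $J\ge6$. For $H\ge1$ put
\[
\Delta_H=3\Delta\sqrt{H/J}+C\sqrt{H(H+J)}\,\log(H+J+\log r).
\]
Then $\IP(Y\ge m+\Delta_H)\le e^{-H}$. If $H\le J$, then also $\IP(Y\le m-\Delta_H)\le e^{-H}$.
\end{lemma}

\begin{proof}
Suppose that one of these events, $\mathcal A$, has probability greater than $e^{-H}$. We use F\"ollmer's drift \cite{Le13}. It provides a standard Gaussian vector $W$, the value of a Brownian motion at time $1$, and the integral $U$ of an adapted drift. These satisfy $W+U\in\mathcal A$ almost surely and $\IE\|U\|^2\le2H$. Moreover, for every real $t$, the law of $W+tU$ has relative entropy at most $t^2H$. Put $k=\sqrt{J/(8H)}$.

The second $t$-derivative of $X_S(p,q)$ at $W+tU$ is a mean of $\sum_z\ell_z\phi''U_z^2$ minus a variance, where $\ell_z$ is the number of visits to $z$. So it is at most $C\|U\|^2\max_z\mathcal G_S(z)$.

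With probability at least $3/4$, we have $\|U\|^2\le16H$, and every relevant ball of radius $C(H+J+\log r)$ contains more than $16(H+J)$ sites with $W_z\ge1$. On this event, \eqref{loops} shows that $Y(W+tU)-\Theta Ht^2$ is concave for $|t|\le\max(1,k)$, where $\Theta=C\log(H+J+\log r)$.

If $\mathcal A$ is the upper event and $Y(W)\le m$, concavity gives
\[
Y(W-kU)\le m-k\Delta_H+\Theta Hk(1+k)\le m-\Delta .
\]
If $\mathcal A$ is the lower event, we may assume $k>1$, since otherwise $\Delta_H\ge\Delta$. Then the same bound holds for $Y(W+kU)$ when $Y(W)\ge m$.

In either case, a law of relative entropy at most $J/8$ gives mass at least $1/4$ to an event of probability at most $e^{-J}$. The entropy inequality bounds this mass by $(J/8+\log2)/J<1/4$, a contradiction.
\end{proof}

\begin{thebibliography}{KRS23}
\bibitem[Al97]{Al97} {\sc K.\ S.\ Alexander} (1997) Approximation of subadditive functions and convergence rates in limiting-shape results. \textit{Ann. Probab.} \textbf{25}, 30--55.
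\bibitem[BK93]{BK93} {\sc J.\ van den Berg; H.\ Kesten} (1993) Inequalities for the time constant in first-passage percolation. \textit{Ann. Appl. Probab.} \textbf{3}, 56--80.
\bibitem[Ch23]{Ch23} {\sc W.-K.\ Chen} (2023) A Gaussian convexity for logarithmic moment generating functions with applications in spin glasses. \textit{arXiv:2311.08351}.
\bibitem[Fl08]{Fl08} {\sc M.\ Flury} (2008) Coincidence of Lyapunov exponents for random walks in weak random potentials. \textit{Ann. Probab.} \textbf{36}, 1528--1583.
\bibitem[GM21]{GM21} {\sc E.\ Gwynne; J.\ Miller} (2021) Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \textit{Invent. Math.} \textbf{223}, 213--333.
\bibitem[IV08]{IV08} {\sc D.\ Ioffe; Y.\ Velenik} (2008) Ballistic phase of self-interacting random walks. \textit{arXiv:0710.3095}.
\bibitem[IV10]{IV10} {\sc D.\ Ioffe; Y.\ Velenik} (2010) Stretched polymers in random environment. \textit{arXiv:1011.0266}.
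\bibitem[IV12]{IV12} {\sc D.\ Ioffe; Y.\ Velenik} (2012) Self-attractive random walks: the case of critical drifts. \textit{Comm. Math. Phys.} \textbf{313}, 209--235; \textit{arXiv:1104.4615}.
\bibitem[JRS26]{JRS26} {\sc C.\ Janjigian; F.\ Rassoul-Agha; T.\ Sepp\"al\"ainen} (2026) Differentiability of the shape function in the planar corner growth model. \textit{arXiv:2611.33433}.
\bibitem[KM12]{KM12} {\sc E.\ Kosygina; T.\ Mountford} (2012) Crossing velocities for an annealed random walk in a random potential. \textit{Stochastic Process. Appl.} \textbf{122}, 277--304.
\bibitem[KRS23]{KRS23} {\sc A.\ Krishnan; F.\ Rassoul-Agha; T.\ Sepp\"al\"ainen} (2023) Geodesic length and shifted weights in first-passage percolation. \textit{Comm. Amer. Math. Soc.} \textbf{3}, 209--289.
\bibitem[Le13]{Le13} {\sc J.\ Lehec} (2013) Representation formula for the entropy and functional inequalities. \textit{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{49}, 885--899.
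\bibitem[OA26]{OA26} {\sc OpenAI} (2026) Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, github.com/openai/math.
\bibitem[PV18]{PV18} {\sc G.\ Paouris; P.\ Valettas} (2018) A Gaussian small deviation inequality for convex functions. \textit{Ann. Probab.} \textbf{46}, 1441--1454.
\bibitem[SW85]{SW85} {\sc W.\ Stromquist; D.\ R.\ Woodall} (1985) Sets on which several measures agree. \textit{J. Math. Anal. Appl.} \textbf{108}, 241--248.
\bibitem[Sz95]{Sz95} {\sc A.-S.\ Sznitman} (1995) Crossing velocities and random lattice animals. \textit{Ann. Probab.} \textbf{23}, 1006--1023.
\bibitem[Ze98]{Ze98} {\sc M.\ P.\ W.\ Zerner} (1998) Directional decay of the Green's function for a random nonnegative potential on $\IZ^d$. \textit{Ann. Appl. Probab.} \textbf{8}, 246--280.
\bibitem[Zy09]{Zy09} {\sc N.\ Zygouras} (2009) Lyapounov norms for random walks in low disorder and dimension greater than three. \textit{Probab. Theory Related Fields} \textbf{143}, 615--642.
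\bibitem[Zy13]{Zy13} {\sc N.\ Zygouras} (2013) Strong disorder in semidirected random polymers. \textit{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{49}, 753--780.
\end{thebibliography}

\end{document}
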